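\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Assumption}{Assumption}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nc}{\mathcal N}
\newcommand{\BMO}{\mathrm{BMO}}

\title{Anisotropic KPZ equations on the whole space:\\ a splitting approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct global solutions of the singular equation $\partial_tu=\frac12\Delta u+\frac12\nabla u\cdot A\nabla u+\xi$ for every symmetric matrix $A$, on the torus and on $\R^d$. The noise is Gaussian with finite range of dependence, and for $d\ge2$ its regularity may be arbitrarily close to the critical one. Neither the Cole--Hopf transform nor convexity is available. Our tool is the fixed-point and splitting method for quadratic backward SDEs. It shows that the regularised solutions are holomorphic in the amplitude of the initial condition, on a strip that does not depend on the regularisation. Convergence for small data therefore extends to all data, and then to all times. A percolation argument gives convergence on $\R^d$, with a limit that does not feel boundary conditions.

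\vspace{0.8em}
\noindent{\bf Key words:} KPZ equation, singular SPDEs, global well-posedness, quadratic BSDEs, BMO martingales.

\vspace{0.5em}
\noindent{\bf AMS 2020 subject classifications:} 60H17, 60L30, 60H10, 35K55.
\end{abstract}

\section{Introduction}

Kardar, Parisi and Zhang \cite{kpz} proposed a stochastic PDE for the height of a growing interface. Over a substrate of dimension $d\ge2$ the growth need not be isotropic, and Wolf \cite{wolf} observed that the signature of the nonlinearity then matters. The general form of the equation is
\begin{equation}\label{kpz}
\partial_tu=\tfrac12\Delta u+\tfrac12\nabla u\cdot A\nabla u+\xi,
\end{equation}
where $A$ is a symmetric matrix and $\xi$ a random distribution. It is also the Isaacs equation of a zero-sum game in a rough random environment, in which the two players act along the positive and the negative directions of $A$.

\vspace{0.3em}
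Let us recall what it means to solve \eqref{kpz}. If $\xi$ has parabolic regularity $\alpha-2$ with $\alpha<1$, then $u$ is only $\alpha$-H\"older and the nonlinearity is not defined. One mollifies the noise, adds diverging counterterms, and asks whether the solutions converge. The equation is subcritical when $\alpha>0$. After the work of Hairer \cite{hai13,hai14} and its extensions \cite{bhz,bcch,ch,hs}, convergence is known on the torus up to a random blow-up time. That theory does not say whether blow-up occurs. On $\R^d$ it gives no solution even for a short time, because the noise is not uniformly controlled in space.

\vspace{0.3em}
When $A$ is a multiple of the identity, the Cole--Hopf transform makes the equation linear. It underlies the global results of Bertini and Giacomin \cite{bg}, Hairer and Labb\'e \cite{hl}, and Perkowski and Rosati \cite{pr}. On the one-dimensional torus, Gubinelli and Perkowski \cite{gp} gave another proof through a control representation, which uses convexity. The work closest to ours is that of Zhang, Zhu and Zhu \cite{zzz}, who solve singular Hamilton--Jacobi equations on $\R^d$ without the transform. Their method is paracontrolled, which restricts it to $\alpha>1/3$, and it reaches quadratic Hamiltonians only for $d=1$. In higher dimension the growth must be subquadratic. Global bounds for other singular equations rely on damping \cite{cmw}, or concern equations without a quadratic gradient term \cite{cfw}. To our knowledge, the global solvability of \eqref{kpz} for a general matrix $A$ has remained open on $\R^d$, and also on the torus for small $\alpha$.

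\vspace{0.3em}
We settle both questions, for every $A$ and, when $d\ge2$, for every $\alpha>0$ (Theorems \ref{th.torus} and \ref{th.main}). The method comes from the theory of quadratic backward SDEs. Tevzadze \cite{tev} solved these equations for small terminal conditions by a contraction in BMO. He then cut a bounded terminal condition into small pieces, and absorbed the solution already built into a change of measure. Kazi-Tani, Possama\"i and Zhou \cite{kpzh} extended this scheme to equations with jumps. What matters for us is that the admissible size of a piece does not depend on the solution around which one expands. In our setting the diverging terms only enter the change of measure, so this size does not depend on the mollification either. We let the pieces be complex. The regularised solutions then become holomorphic in the amplitude of the initial condition, on a fixed strip, and convergence for small amplitudes propagates to all amplitudes.

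\vspace{0.3em}
On $\R^d$ we must also show that distant regions have little influence. For an indefinite $A$, the BMO bounds that control the speed of propagation are exponential in the local size of the solution, and this is too large where the noise is worst. We therefore use them only where the noise is moderate, and we prove that the remaining region does not percolate.

\vspace{0.3em}
Several ingredients are borrowed. Kramkov and Pulido \cite{kp} proved that small solutions of quadratic BSDEs are analytic in the data. Continuation out of a perturbative regime along a complex neighbourhood of the real axis is classical in statistical mechanics, see \cite{bar}. The comparison principle was used to rule out blow-up of a singular equation in \cite{cfg}. Our percolation estimate follows Gou\'er\'e \cite{gou}. We do not treat systems, coefficients depending on $u$, or the critical case of space-time white noise in $d=2$, for which we refer to \cite{cet}. Unlike \cite{zzz}, we use the independence of the noise in distant regions.

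\vspace{0.3em}
Section \ref{s2} fixes the notation and states the results we quote. Section \ref{s3} gives the assumption on the noise and first estimates. Section \ref{s4} deals with short times and small data, Section \ref{s5} with arbitrary data on the torus, and Section \ref{s6} with the whole space.

\section{Preliminaries}\label{s2}

\subsection{Notations}

We fix $d\ge1$ and $T\ge1$. Multiplying $u$ and $\xi$ by a constant, we may assume that the operator norm of $A$ is at most $1$. For $p\in\mathbb C^d$ put $Q(p):=\frac12\sum_{i,j}A_{ij}p_ip_j$, so that
\begin{equation}\label{Q}
|Q(p)|\le\tfrac12|p|^2,\qquad |Q(p)-Q(p')|\le\tfrac12|p-p'|\,|p+p'|.
\end{equation}
We write $B(x,r):=\{y:|y-x|_\infty\le r\}$ for closed cubes, and $\T_\ell:=\R^d/\ell\Z^d$. Functions on $\T_\ell$ are identified with periodic functions. The H\"older norm $\|\cdot\|_{C^\eta}$ includes the supremum norm.

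\vspace{0.3em}
Let $\zeta$ be a Gaussian white noise, either on $\R\times\R^d$, or on $\R^d$ and constant in time. Let $\varrho$ be a distribution on the same space, and $(\delta_\eps)_{0<\eps\le1}$ a smooth approximate identity, all supported in the unit cube. We set
$$\xi:=\varrho*\zeta,\qquad \xi_\eps:=\delta_\eps*\xi .$$
For an integer $\ell\ge10$, we define $\xi^\ell_\eps$ in the same way from the periodic extension of the restriction of $\zeta$ to $x\in[-\ell/2,\ell/2)^d$. Then $\xi_\eps^\ell=\xi_\eps$ on $B(0,\ell/2-3)$.

\subsection{The space BMO}

Our backward equations are driven by an auxiliary Brownian motion $W$ on an interval $[0,\tau]$, with its own augmented filtration. The noise $\xi$ is frozen in these arguments. We write $P$ and $E$ for the auxiliary probability and expectation, and $\P$ and $\E$ for those of the noise. For a predictable $\mathbb C^d$-valued process $Z$, let
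$$\|Z\|_{\BMO}^2:=\sup_\sigma\Big\|E_\sigma\int_\sigma^\tau|Z_r|^2dr\Big\|_\infty,$$
where $\sigma$ runs over stopping times. The processes of finite norm form a Banach space. We use the energy inequality \cite{kaz}: if $a\ge0$ and $E_\sigma\int_\sigma^\tau a_r\,dr\le m$ for all $\sigma$, then
\begin{equation}\label{energy}
E_\sigma\Big[\Big(\int_\sigma^\tau a_r\,dr\Big)^2\Big]\le2m^2 .
\end{equation}

\subsection{A word on regularity structures}

Let $\alpha\in(0,1)$ be irrational and $\gamma\in(2-\alpha,2)$. We use the regularity structure that \cite{bhz} attaches to \eqref{kpz} when the noise symbol $\Xi$ has degree $\alpha-2$, with a compactly supported truncation of the heat kernel. Only finitely many trees matter. For a periodic admissible model $\Pi$, we denote by $\|\Pi\|$ its norm over the time interval $[-2,T+3]$.

\vspace{0.3em}
Fix $\eta\in(0,\alpha)$, $s\in[0,T]$ and $\tau\in(0,1]$. Let $\mathcal D$ be the space $\mathcal D^{\gamma,\eta}$ of singular modelled distributions on $(s,s+\tau]\times\T_\ell$ with values in the solution sector. The lowest nonzero degree in this sector is $\alpha$. For $\phi\in C^\eta(\T_\ell)$ and $m\in\R$, consider the map
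$$\mathcal M(U):=G\phi+\mathcal P\,\mathbf 1_{t>s}\big(Q(DU)+m\,\Xi\big),$$
where $G\phi$ is the lift of the heat flow started from $\phi$ at time $s$, and $\mathcal P$ is the abstract heat convolution. We need the following two facts.

\vspace{0.5em}
\noindent{\bf (F1)} \cite[Propositions 6.12 and 6.15, Theorem 7.1, Lemmas 7.3 and 7.5]{hai14}. There are $\kappa>0$ and $C$ such that $\|G\phi\|_{\mathcal D}\le C\|\phi\|_{C^\eta}$ and
\begin{align*}
\|\mathcal M(U)-G\phi\|_{\mathcal D}&\le C\tau^\kappa\big(\|U\|_{\mathcal D}^2+|m|\big),\\
\|\mathcal M(U)-\mathcal M(V)\|_{\mathcal D}&\le C\tau^\kappa\big(\|U\|_{\mathcal D}+\|V\|_{\mathcal D}\big)\|U-V\|_{\mathcal D}.
\end{align*}
The constant $C$ does not depend on $s$ or $\tau$, and depends on the model only through an upper bound for $\|\Pi\|$. The corresponding Lipschitz estimates with respect to the model also hold.

\vspace{0.5em}
These results apply for every $\alpha>0$. Indeed, the argument of $\mathcal P$ has regularity at least $\alpha-2>-2$, blow-up exponent $2\eta-2>-2$, and order $\gamma+\alpha-2>0$.

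\vspace{0.5em}
\noindent{\bf (F2)} \cite{bhz,bcch}. Let $\Pi_\eps$ be the BPHZ model of $\xi_\eps^\ell$, and let $U$ be a fixed point of $\mathcal M$ with $m=1$. The coefficient of $\mathbf 1$ in $U$ is the classical solution, with initial condition $\phi$ at time $s$, of
\begin{equation}\label{eq}
\partial_tu=\tfrac12\Delta u+Q(\nabla u)+c_\eps\cdot\nabla u+\xi_\eps-C_\eps,
\end{equation}
with $\xi_\eps^\ell$ in place of $\xi_\eps$. Here $C_\eps\in\R$ and $c_\eps\in\R^d$ are deterministic.

\vspace{0.5em}
Let us explain the form of the counterterms. A tree with $n$ noises and $k$ vertices having a single child has degree $n\alpha-2+k$, and it contributes a polynomial of degree $k$ in $\nabla u$. Only trees of negative degree contribute, so $k\le1$. Those carrying polynomial decorations contribute nothing, since $D^2Q$ and the coefficient of $\Xi$ are constant. Finally, $C_\eps$ and $c_\eps$ are computed from the law of the noise in a fixed bounded set, because the kernel has compact support. They are therefore the same for all periods $\ell\ge\ell_0$, for some integer $\ell_0\ge10$ that does not depend on $\eps$. We use these same constants on $\R^d$.

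\section{The renormalised equation}\label{s3}

\subsection{The noise}

The next assumption is in force from now on. It is the usual input of the local theory.

\begin{Assumption}\label{ass}
There is an irrational $\alpha\in(0,1)$ such that, for every integer $\ell\ge\ell_0$, the BPHZ models $\Pi_\eps$ of $\xi_\eps^\ell$ converge in probability as $\eps\to0$, and $\sup_\eps\E\|\Pi_\eps\|^p<\infty$ for all $p\ge1$.
\end{Assumption}

\begin{Remark}\label{rem.ex}\rm
The BPHZ theorem \cite{ch,hs} gives Assumption \ref{ass}, with a limit that does not depend on the mollifier, in the following cases.

\vspace{0.3em}
(i) $d\ge2$, $\zeta$ is a space-time white noise, and $\varrho$ is a function, smooth away from the origin, such that $|D^k\varrho(z)|\le C_k|z|^{a-3-d/2-|k|}$ for some $a\in(0,1)$. Both $|z|$ and $|k|$ are parabolic. The covariance is then $O(|z|^{2a-4})$, and one takes $\alpha$ slightly below $a$. The two power-counting conditions are $2\alpha-2>-(d+2)/2$ and $3\alpha+d-2>0$. They hold for all $\alpha>0$, so the whole subcritical range is covered.

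\vspace{0.3em}
(ii) $d\in\{2,3\}$ and $\xi$ is a spatial white noise, with $\alpha$ slightly below $2-d/2$. The models are then constant in time, and the theorem is applied on $\R^d$.
\end{Remark}

\subsection{First a priori estimates}

Let $\mathcal O$ be a cube, a torus or $\R^d$. A \emph{solution} on $[s,t]\times\mathcal O$ is a continuous function which is $C^{1,2}$, and satisfies \eqref{eq}, on $(s,t]\times\operatorname{int}\mathcal O$. On $\T_\ell$ the noise is always $\xi^\ell_\eps$. Adding a constant to a solution gives a solution. By the interior estimates for equations with quadratic growth \cite[Chapter V]{lsu}, so does taking a locally uniform limit at fixed $\eps$.

\begin{Lemma}\label{lem.comp}
{\rm(i)} If $\mathcal O$ is a cube or a torus, two solutions that are ordered on the parabolic boundary of $[s,t]\times\mathcal O$ are ordered everywhere.

{\rm(ii)} For every $\phi\in C(\T_\ell)$ there is a unique solution $t\mapsto S^\eps_{s,t}\phi$ on $[s,\infty)\times\T_\ell$ started from $\phi$, and
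\begin{equation}\label{contr}
\|S_{s,t}^\eps\phi-S^\eps_{s,t}\phi'\|_\infty\le\|\phi-\phi'\|_\infty .
\end{equation}
\end{Lemma}

\begin{proof}
The difference $w$ of two solutions $u,u'$ satisfies
\begin{equation}\label{lin}
\partial_tw=\tfrac12\Delta w+b\cdot\nabla w,\qquad b:=c_\eps+\tfrac12A(\nabla u+\nabla u').
\end{equation}
The weak maximum principle gives (i) and \eqref{contr}. For smooth $\phi$, each derivative $\partial_iu$ solves a linear equation without zeroth-order term and with source $\partial_i\xi_\eps^\ell$. It stays bounded on bounded time intervals, so the local smooth solution is global. Continuous data are reached by \eqref{contr}.
\end{proof}

The next lemma links \eqref{eq} to a quadratic BSDE. Neither the noise nor the counterterms appear in its conclusions.

\begin{Lemma}\label{lem.bsde}
Let $u,v$ be solutions with bounded gradients on $[s,t]\times\mathcal O$, where $\mathcal O$ is a cube or a torus. Let $X_0=x$ and
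$$dX_r=\big(c_\eps+A\nabla v(t-r,X_r)\big)dr+dW_r,$$
up to the time $\sigma^*$, which is the minimum of $t-s$ and the hitting time of $\partial\mathcal O$. Put $Y_r:=(u-v)(t-r,X_r)$ and $Z_r:=\nabla(u-v)(t-r,X_r)$. Then, on $[0,\sigma^*]$,
\begin{equation}\label{bsde}
dY_r=-Q(Z_r)\,dr+Z_r\cdot dW_r .
\end{equation}
Moreover:

{\rm(i)} $e^{-Y}$ is a submartingale;

{\rm(ii)} $E\int_0^{\sigma^*}|Z_r|^2dr\le\exp\big(2\operatorname{osc}(u-v)\big)$;

{\rm(iii)} if $\mathcal O$ is a torus and $|u-v|\le1/4$, then $\|Z\|_{\BMO}\le1/2$.
\end{Lemma}

\begin{proof}
The function $w=u-v$ satisfies $\partial_tw=\frac12\Delta w+(c_\eps+A\nabla v)\cdot\nabla w+Q(\nabla w)$, and It\^o's formula gives \eqref{bsde}. By \eqref{Q}, the drift of $e^{-Y}$ is nonnegative and the drift of $e^{2Y}$ is at least $e^{2Y}|Z|^2$. This proves (i) and (ii). In case (iii), It\^o's formula for $Y^2$ gives $\|Z\|^2_{\BMO}\le\frac1{16}+\frac14\|Z\|_{\BMO}^2$, and this norm is finite.
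\end{proof}

\section{Short times and small data}\label{sec.small}\label{s4}

We first put the local theory in the form that we need. Fix $\ell\ge\ell_0$ and set $\Nc_\eps:=2+\|\Pi_\eps\|$.

\begin{Proposition}\label{prop.loc}
For every $\eta\in(0,\alpha)$ there are deterministic constants $q$ and $C$ with the following properties. Let $s\in[0,T]$, $K\ge1$ and $\|\phi\|_{C^\eta}\le K$.

{\rm(i)} If $0<t-s\le(K\Nc_\eps)^{-q}$, then
\begin{equation}\label{loc}
\|S^\eps_{s,t}\phi-\phi\|_\infty\le\frac1{20},\qquad \|S^\eps_{s,t}\phi\|_{C^\alpha}\le\frac{CK}{t-s}.
\end{equation}

{\rm(ii)} Suppose that, for a given realisation of the noise, the models $\Pi_{\eps_n}$ converge, and let $\Nc:=\sup_n\Nc_{\eps_n}$. Then $S^{\eps_n}_{s,\cdot}\phi$ converges uniformly on $[s,s+(K\Nc)^{-q}]\times\T_\ell$, to the local solution associated with the limiting model.
\end{Proposition}

\begin{proof}
Multiply the action of $\Pi_\eps$ on each tree with $n$ noises by $\Nc_\eps^{-n}$. This gives an admissible model whose norm is bounded by a deterministic constant. It turns the fixed-point problem with $m=1$ into the one with $m=\Nc_\eps$, and does not change the coefficient of $\mathbf 1$.

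Let $\tau=(K\Nc_\eps)^{-q}$, and recall that $K\Nc_\eps\ge2$. By (F1), if $q$ is large enough, $\mathcal M$ maps the ball of radius $1/40$ around $G\phi$ into itself, with Lipschitz constant at most $1/2$. Let $U$ be its fixed point. The heat flow moves $\phi$ by at most $CK\tau^{\eta/2}$, which is less than $1/40$ for large $q$. With (F2), this gives the first bound in \eqref{loc}. The second follows from $\|U\|_{\mathcal D}\le CK$ and the definition of $\mathcal D$, since $\gamma<2$ and the lowest nonzero degree is $\alpha$.

For (ii), rescale all the models by the same factor $\Nc$. The maps $\mathcal M$ are then uniform contractions and are Lipschitz in the model, so their fixed points converge.
\end{proof}

For a large initial condition, the time of existence in Proposition \ref{prop.loc} is short, and this is what could lead to blow-up. We shall get around it with the fixed-point theorem of \cite{tev,kpzh}, which does not involve the length of the time interval. We need it with a complex parameter, as in \cite{kp}.

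\begin{Proposition}\label{prop.small}
Let $\psi$ be a function of $(W_r)_{r\le\tau}$ with $|\psi|\le M$. For every $\mu\in\mathbb C$ with $|\mu|<1/(4M)$, the equation
\begin{equation}\label{cbsde}
Y_r=\mu\psi+\int_r^\tau Q(Z_{r'})\,dr'-\int_r^\tau Z_{r'}\cdot dW_{r'}
\end{equation}
has exactly one solution with $\|Z\|_{\BMO}\le1/2$. Its initial value $y(\mu)$ is holomorphic in $\mu$, and $|y(\mu)|\le1/2$.
\end{Proposition}

\begin{proof}
Let $\Gamma_\mu(Z)$ be the integrand in the martingale representation of $\mu\psi+\int_0^\tau Q(Z_r)dr$. Solutions of \eqref{cbsde} correspond to fixed points of $\Gamma_\mu$. The quantity $E_\sigma\int_\sigma^\tau|\Gamma_\mu(Z)_r|^2dr$ is the conditional variance of $\mu\psi+\int_\sigma^\tau Q(Z_r)dr$. Hence \eqref{Q}, \eqref{energy} and the Cauchy--Schwarz inequality give
\begin{align*}
\|\Gamma_\mu(Z)\|_{\BMO}&\le\tfrac14+\tfrac1{\sqrt2}\|Z\|_{\BMO}^2,\\
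\|\Gamma_\mu(Z)-\Gamma_\mu(Z')\|_{\BMO}&\le\tfrac1{\sqrt2}\|Z+Z'\|_{\BMO}\|Z-Z'\|_{\BMO}.
\end{align*}
So $\Gamma_\mu$ maps the closed ball of radius $1/2$ into itself, with Lipschitz constant $1/\sqrt2$. The Picard iterates started from $0$ are polynomials in $\mu$, and they converge uniformly on the disc. The fixed point $Z^\mu$ is therefore holomorphic in $\mu$, and so is
$$y(\mu)=E\Big[\mu\psi+\int_0^\tau Q(Z_r^\mu)\,dr\Big].$$
Finally, $|y(\mu)|\le\frac14+\frac18$.
\end{proof}

\section{Global existence on the torus}\label{s5}

We now split the initial condition. Proposition \ref{prop.small} allows a step of size $1/4$ in supremum norm away from any real solution, however large or rough that solution is. Pasting these steps gives the following.

\begin{Proposition}\label{prop.strip}
Let $\phi\in C(\T_\ell)$ with $\|\phi\|_\infty\le M$. For all $\eps$, $s\le t$ and $x$, the function
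\begin{equation}\label{F}
F(\lambda):=S^\eps_{s,t}(\lambda\phi)(x),\qquad\lambda\in\R,
\end{equation}
extends holomorphically to the strip $\{|\operatorname{Im}\lambda|<1/(4M)\}$, where it satisfies
\begin{equation}\label{Fbound}
|F(\lambda)-F(0)|\le M|\operatorname{Re}\lambda|+\tfrac12 .
\end{equation}
\end{Proposition}

\begin{proof}
Assume first that $\phi$ is smooth, and fix $\lambda_1\in\R$. Let $X$ be the diffusion of Lemma \ref{lem.bsde} for $v=S^\eps_{s,\cdot}(\lambda_1\phi)$. Its drift is smooth, so $\psi:=\phi(X_{t-s})$ is a function of $W$. Take a real $\mu$ with $|\mu|<1/(4M)$, and let $u=S^\eps_{s,\cdot}((\lambda_1+\mu)\phi)$. By \eqref{contr}, $|u-v|\le1/4$. By Lemma \ref{lem.bsde}, the associated pair $(Y,Z)$ solves \eqref{cbsde} and $\|Z\|_{\BMO}\le1/2$. The uniqueness in Proposition \ref{prop.small} yields
$$F(\lambda_1+\mu)=F(\lambda_1)+y(\mu).$$
The right-hand side extends $F$ to the disc of centre $\lambda_1$ and radius $1/(4M)$. When two such discs meet, their intersection is convex and contains a real interval, so the two extensions agree on it. The discs cover the strip. Choosing $\lambda_1=\operatorname{Re}\lambda$ and using \eqref{contr} gives \eqref{Fbound}.

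A continuous $\phi$ is a uniform limit of smooth functions bounded by $M$. We conclude with \eqref{contr}, \eqref{Fbound} and Vitali's theorem.
\end{proof}

\begin{Corollary}\label{cor}
Let $M\ge1$ and $\lambda_0\in(0,1)$. There is $\vartheta\in(0,1]$, depending only on $M$ and $\lambda_0$, with the following property. Let $F_1,F_2$ be two functions of the form \eqref{F} with $\|\phi\|_\infty\le M$, for possibly different $\eps$ and $x$. If $|F_1-F_2|\le\delta\le1$ on $[-\lambda_0,\lambda_0]$, then
$$|F_1(1)-F_2(1)|\le6M\delta^\vartheta .$$
\end{Corollary}

\begin{proof}
By \eqref{Fbound}, $|F_1-F_2|\le6M$ on the rectangle $\{|\operatorname{Re}\lambda|<2,\ |\operatorname{Im}\lambda|<1/(4M)\}$. Remove the segment $[-\lambda_0,\lambda_0]$ from this rectangle, and let $\vartheta>0$ be the harmonic measure of the segment seen from $1$. The claim is the two-constants theorem \cite[Section 4.3]{ran}.
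\end{proof}

\begin{Theorem}\label{th.torus}
Let Assumption \ref{ass} hold, and let $\ell\ge\ell_0$ and $\phi\in C(\T_\ell)$. Then $S^\eps_{0,\cdot}\phi$ converges in probability, uniformly on $[0,T]\times\T_\ell$, as $\eps\to0$. If $\phi$ is H\"older continuous, the limit is almost surely locally bounded from $(0,T]$ to $C^\alpha(\T_\ell)$. In particular, the maximal solution given by the theory of regularity structures does not blow up.
\end{Theorem}

\begin{proof}
Take a sequence $\eps_n\to0$ along which the models converge almost surely, and fix a realisation for which they converge. Let $\Nc:=\sup_n\Nc_{\eps_n}$ and $\tau:=\Nc^{-q}$, where $q$ is given by Proposition \ref{prop.loc} for $\eta=\alpha/2$.

\vspace{0.3em}
{\bf Step 1.} We show that $S^{\eps_n}_{s,\cdot}\phi'$ converges uniformly on $[s,s+\tau]\times\T_\ell$, for every $s\in[0,T]$ and every continuous $\phi'$.

By \eqref{contr}, it is enough to consider $\phi'\in C^{\alpha/2}$. Put $\lambda_0:=1/(2+\|\phi'\|_{C^{\alpha/2}})$. For $|\lambda|\le\lambda_0$, Proposition \ref{prop.loc}(ii) with $K=1$ shows that $S^{\eps_n}_{s,\cdot}(\lambda\phi')$ converges uniformly on $[s,s+\tau]\times\T_\ell$. By \eqref{contr}, the convergence is also uniform in $|\lambda|\le\lambda_0$. Apply Corollary \ref{cor} with $\eps_n$ and $\eps_{n'}$, at the same point $(t,x)$. Since $\vartheta$ does not depend on $(n,n',t,x)$, the sequence $S^{\eps_n}_{s,\cdot}\phi'$ is uniformly Cauchy.

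\vspace{0.3em}
{\bf Step 2.} We iterate. Suppose that $S^{\eps_n}_{0,s}\phi$ converges uniformly to some $\phi'$. By \eqref{contr},
$$\sup_{t\ge s}\|S^{\eps_n}_{0,t}\phi-S^{\eps_n}_{s,t}\phi'\|_\infty\longrightarrow0,$$
so Step 1 extends the convergence up to time $s+\tau$. The number $\tau$ does not depend on $\phi'$, and we reach $T$ in finitely many steps. Call the limit $u$.

Any two sequences tending to $0$ can be interlaced, after extraction, into a sequence along which the models converge almost surely. Hence the whole family is Cauchy in probability.

\vspace{0.3em}
{\bf Step 3.} Let $\phi$ be H\"older continuous. By \eqref{loc}, $u$ is locally bounded in $C^\alpha$ on some interval $(0,s_0]$. Suppose that $u(s)\in C^\alpha$, and define $\lambda_0$ as in Step 1 for $\phi'=u(s)$. For $|\lambda|\le\lambda_0$ and $t\in(s,s+\tau]$, \eqref{loc} gives
$$|S^{\eps_n}_{s,t}(\lambda\phi')(x)-S^{\eps_n}_{s,t}(\lambda\phi')(y)|\le\frac{C|x-y|^\alpha}{t-s}.$$
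Apply Corollary \ref{cor} at the two points $x,y$, and let $n\to\infty$. We find that $u$ is locally bounded in $C^{\alpha\vartheta}$ on $(s,s+\tau]$. Now use \eqref{loc} with $\eta=\alpha\vartheta/2$, starting slightly before any given time of this interval. After passing to the limit, it shows that $u$ is locally bounded in $C^\alpha$ on $(s,s+\tau]$. Advancing by steps of length $\tau/2$ covers $(0,T]$.

By Proposition \ref{prop.loc}(ii), $u$ agrees with the maximal solution as long as the latter exists. The maximal solution can only stop if its H\"older norm blows up, which we have just excluded.
\end{proof}

\section{The equation on the whole space}\label{s6}

We consider the following initial conditions. They include all bounded continuous functions and all uniformly continuous ones, such as tilted planes and wedges.

\begin{Assumption}\label{ass.u0}
The function $u_0:\R^d\to\R$ is continuous, and there is $K\ge1$ such that $|u_0(x)-u_0(y)|\le K(1+|x-y|_\infty)$ for all $x,y$.
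\end{Assumption}

\begin{Theorem}\label{th.main}
Let Assumptions \ref{ass} and \ref{ass.u0} hold.

{\rm(i)} For every $\eps$, almost surely, there is exactly one solution $u_\eps$ of \eqref{eq} on $[0,T]\times\R^d$, started from $u_0$, such that $\sup_{t\le T}|u_\eps(t,x)-u_0(x)|=o(|x|)$ as $|x|\to\infty$.

{\rm(ii)} As $\eps\to0$, $u_\eps$ converges in probability, locally uniformly on $[0,T]\times\R^d$, to a continuous function $u$. Almost surely, $\sup_{t\le T}|u(t,x)-u_0(x)|=O(|x|^{1/2})$.

{\rm(iii)} Let $L_\eps\to\infty$ be integers. Let $\widetilde u_\eps$ be any random solutions of \eqref{eq} on $[0,T]\times B(0,4L_\eps)$, started from $u_0$, with $|\widetilde u_\eps-u_0|\le L_\eps/2$. Then $\widetilde u_\eps$ converges to the same limit $u$, in the same sense.
\end{Theorem}

Part (iii) is a uniqueness statement: the limit does not depend on the boundary values, provided they are not too large. The proof compares the problem with periodic ones. In the rest of this section, constants may depend on $d$, $T$, $K$, $A$ and the law of the noise, but never on $\eps$ or $L$.

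\subsection{Barriers and a priori bounds}

Let $\Lambda:=K+3$. Fix a smooth $\ell_0$-periodic function $\chi$ with values in $[0,1]$, equal to $0$ on $B(0,1)$ and to $1$ on $\partial B(0,2)$. For $z\in\Z^d$, periodise the restriction of $\zeta$ to $z+[-\ell_0/2,\ell_0/2)^d$. The resulting mollified noise equals $\xi_\eps$ on $B(z,2)$.

Proposition \ref{prop.loc}(i), applied to this periodic noise, gives a random variable $N_z\ge1$ with the following property. For all $s\in[0,T]$ and $\iota\in\{-1,0,1\}$, there is a smooth solution $v^\iota$ of \eqref{eq} on $[s,s+1/N_z]\times B(z,2)$ such that
\begin{equation}\label{barrier}
v^\iota(s,\cdot)=\iota\Lambda\chi(\cdot-z),\qquad |v^\iota-\iota\Lambda\chi(\cdot-z)|\le\tfrac1{20}.
\end{equation}
The field $(N_z)$ depends on $\eps$. It is stationary, and its restrictions to two sets at $|\cdot|_\infty$-distance at least $\ell_0$ are independent. By Assumption \ref{ass}, each moment of $N_0$ is bounded uniformly in $\eps$.

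For $x\in\Z^d$, an integer $R\ge1$ and a solution $u$ started from $u_0$, put
$$N(x,R):=\max_{z\in B(x,R)\cap\Z^d}N_z,\qquad D(x,R):=\sup_{[0,T]\times B(x,R)}|u-u_0| .$$

\begin{Lemma}\label{lem.apriori}
There is a constant $C_1$ such that every solution on $[0,T]\times B(x,2R)$ started from $u_0$ satisfies
\begin{equation}\label{apriori}
D(x,R)\le C_1N(x,2R)+\big(D(x,2R)-R\big)^+ .
\end{equation}
\end{Lemma}

\begin{proof}
Fix $y\in B(x,R-1)\cap\Z^d$. Cut $[0,T]$ into $n\le2TN(y,R)$ intervals of length at most $1/N(y,R)$, and let $I=[s,s']$ be one of them. For $z\in B(y,R-1)\cap\Z^d$, compare $u$ on $I\times B(z,2)$ with $v^1$ plus a constant. Lemma \ref{lem.comp}(i) and \eqref{barrier} give
$$\sup_{I\times B(z,1)}u\le\max\Big\{\sup_{B(z,2)}u(s,\cdot)+1,\ \sup_{I\times B(z,2)}u-\Lambda+1\Big\}.$$
For a set $J$ of times, define
$$m_k(J):=\sup_{J\times B(y,k)}u-(K+1)k,\qquad V(J):=\max_{1\le k\le R}m_k(J).$$
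Covering $B(y,k)$ by the cubes $B(z,1)$ with $|z-y|_\infty\le k-1$, we obtain for $1\le k<R$
$$m_k(I)\le\max\big\{V(\{s\})+K+2,\ V(I)-1\big\}.$$
Consequently $V(I)\le\max\{V(\{s\})+K+2,\ m_R([0,T])\}$.

By Assumption \ref{ass.u0}, $V(\{0\})\le u_0(y)+K$ and $m_R([0,T])\le u_0(y)+K+D(y,R)-R$. Induction over the $n$ intervals gives
$$m_1([0,T])\le u_0(y)+K+\big(D(y,R)-R\big)^++n(K+2).$$
Hence $u-u_0\le C_1N(y,R)+(D(y,R)-R)^+$ on $[0,T]\times B(y,1)$, with $C_1:=4K+1+2T(K+2)$. The barrier $v^{-1}$ gives the same bound for $u_0-u$. It remains to take the maximum over $y$.
\end{proof}

Let $R_1\ge8C_1^2$ be an integer, to be fixed in Lemma \ref{lem.perc}. Call a site $x\in\Z^d$ \emph{good} if $N(x,r)\le\sqrt r$ for all integers $r\ge R_1$. For an integer $L>R_1$, call a solution \emph{$L$-admissible} if it is defined on $[0,T]\times B(0,4L)$, starts from $u_0$, and satisfies $|u-u_0|\le L/2$ there.

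\begin{Corollary}\label{cor.good}
If $u$ is $L$-admissible and $x\in B(0,L+1)$ is good, then $D(x,R_1)\le R_1/2$.
\end{Corollary}

\begin{proof}
Let $R\ge R_1$. If $D(x,2R)\le R$, then \eqref{apriori} gives $D(x,R)\le C_1\sqrt{2R}\le R/2$. The hypothesis holds for the number $R=2^jR_1$ that lies in $[L/2,L)$. We conclude by downward induction on $j$.
\end{proof}

\subsection{The bad region does not percolate}

Call $z\in\Z^d$ a \emph{source} if $N_z^2>R_1$, and give it the radius $\rho_z:=N_z^2+1$. Let $\mathcal B$ be the union of the cubes $B(z,\rho_z)$ over all sources. If $x$ is not good, some source $z$ satisfies $|z-x|_\infty<N_z^2$, and therefore $B(x,1)\subset\mathcal B$. The next proof is the renormalisation argument of \cite{gou}.

\begin{Lemma}\label{lem.perc}
One can choose $R_1$ and $C$ so that, for all $\eps$ and all integers $L\ge\ell_0^2$, the following event $\Omega_{\eps,L}$ has probability at least $1-CL^{-2}$: every continuous path in $\mathcal B\cap B(0,L)$ stays within $|\cdot|_\infty$-distance $3\sqrt L$ of its starting point.
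\end{Lemma}

\begin{proof}
For an integer $r\ge\ell_0$, let $\mathcal B_r$ be the union of the source cubes of radius at most $r$. Let $\mathcal E(x,r)$ be the event that some path in $\mathcal B_r$ joins $B(x,r)$ to $\partial B(x,2r)$. It depends only on the $N_z$ with $z\in B(x,3r)$. Put $\pi(r):=\P(\mathcal E(0,r))$.

\vspace{0.3em}
{\bf Step 1.} Suppose that $\mathcal E(0,20r)$ occurs and that no source in $B(0,60r)$ has radius larger than $r$. The path then lies in $\mathcal B_r$, and it crosses $\partial B(0,25r)$ and $\partial B(0,35r)$. So $\mathcal E(x_1,r)$ and $\mathcal E(x_2,r)$ occur for two points of $r\Z^d$, one on each of these boundaries. These two events are independent. With $C_d:=71^{2d}$, we get
$$\pi(20r)\le C_d\,\pi(r)^2+(121r)^d\,\P\big(N_0^2>\max\{R_1,r-1\}\big).$$
Let $k:=2d+4$. By the moment bounds, the last term is at most $Cr^{-k}/R_1$, with $C$ independent of $R_1$. Likewise $\pi(\ell_0)\le C/R_1$. Put $r_j:=20^j\ell_0$ and $a_j:=C_d\pi(r_j)$. For $R_1$ large enough,
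$$a_0\le\tfrac12\,20^{-k},\qquad a_{j+1}\le a_j^2+\tfrac14\,20^{-k(j+2)}.$$
By induction $a_j\le\frac12\,20^{-k(j+1)}$, and so $\pi(r_j)\le Cr_j^{-k}$.

\vspace{0.3em}
{\bf Step 2.} Choose $r=r_j\in(\sqrt L/20,\sqrt L]$. By the moment bounds and a union bound, the probability that a source cube of radius larger than $r$ meets $B(0,L)$ is at most $CL^{-2}$. By Step 1, the probability that $\mathcal E(x,r)$ occurs for some $x\in r\Z^d\cap B(0,2L)$ is at most $CL^dr^{-k}\le CL^{-2}$. Outside these two events, a path in $\mathcal B\cap B(0,L)$ lies in $\mathcal B_r$. It starts in some $B(x,r)$ and cannot reach $\partial B(x,2r)$.
\end{proof}

\subsection{A locality estimate}

Let $u,u'$ be two $L$-admissible solutions, and let $b$ be the drift \eqref{lin} of their difference. We have no bound on $b$ that is uniform in $\eps$. We show nevertheless that each good site delays the corresponding diffusion. Put $\tau_1:=R_1^{-1/2}$.

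\begin{Lemma}\label{lem.hold}
There is a constant $p>0$ with the following property. Let $z\in B(0,L+1)$ be good, $x\in B(z,1)$, and $0<s<t\le T$ with $t-s\le\tau_1$. The diffusion $dX_r=b(t-r,X_r)dr+dW_r$, started from $x$, avoids $\partial B(z,2)$ up to time $t-s$ with probability at least $p$.
\end{Lemma}

\begin{proof}
Since $N_z\le\sqrt{R_1}$, the barriers \eqref{barrier} exist on $[s,t]\times B(z,2)$. Let $\bar P$ be the law of the stopped diffusion of Lemma \ref{lem.bsde} for $v=v^0$, whose drift is $\bar b:=c_\eps+A\nabla v^0$. Let $P$ be the law of the stopped diffusion with drift $b$, and let $\mathcal A$ be the event in the statement.

\vspace{0.3em}
{\bf Step 1.} We show that $\bar P(\mathcal A)\ge1/2$. The function $v^1-v^0$ is at most $1/10$ at $(t,x)$. It is at least $-1/10$ everywhere, and at least $\Lambda-1/10$ on the lateral boundary. Lemma \ref{lem.bsde}(i) gives
$$e^{-1/10}\le e^{1/10}\big(1-(1-e^{-\Lambda})\bar P(\mathcal A^c)\big).$$
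As $\Lambda\ge4$, it follows that $\bar P(\mathcal A^c)\le1/2$.

\vspace{0.3em}
{\bf Step 2.} By Corollary \ref{cor.good}, the oscillations of $u-v^0$ and $u'-v^0$ on $[s,t]\times B(z,2)$ are at most $M_0:=R_1+6K+1$. Moreover
$$|b-\bar b|^2\le\tfrac12|\nabla(u-v^0)|^2+\tfrac12|\nabla(u'-v^0)|^2 .$$
By Girsanov's theorem and Lemma \ref{lem.bsde}(ii), the relative entropy of $\bar P$ with respect to $P$ satisfies
$$H(\bar P\,|\,P)=\tfrac12\bar E\int_0^{\sigma^*}|b-\bar b|^2(t-r,X_r)\,dr\le\tfrac12e^{2M_0}.$$
The entropy inequality $\bar P(\mathcal A)\log(1/P(\mathcal A))\le H(\bar P\,|\,P)+\log2$ now gives the result, with $p:=\frac14\exp(-e^{2M_0})$.
\end{proof}

\begin{Proposition}\label{prop.local}
There are $C,c>0$ such that, for all $\eps$ and all integers $L>\max\{R_1,\ell_0^2\}$, the following holds on $\Omega_{\eps,L}$. Any two $L$-admissible solutions satisfy
$$|u-u'|\le Ce^{-c\sqrt L}\quad\text{on }[0,T]\times B(0,L/2).$$
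\end{Proposition}

\begin{proof}
Fix $x\in B(0,L/2)$ and $0<t_0<t\le T$. Let $X$ be the diffusion started from $x$, on the time interval $[0,t-t_0]$, whose drift is $b(t-r,\cdot)$ in $B(0,2L)$ and $0$ outside. This drift is bounded, so $X$ is well defined in law and is strong Markov. Stopping times that do not occur by time $t-t_0$ are set to $+\infty$. Let $\sigma$ be the hitting time of $\partial B(0,L)$. By \eqref{lin} and It\^o's formula,
\begin{equation}\label{rep}
|u-u'|(t,x)\le\sup_{B(0,L)}|u-u'|(t_0,\cdot)+L\,P(\sigma<\infty).
\end{equation}

Let $\mathcal G$ be the union of the cubes $B(z,1)$ over the good sites $z\in B(0,L+1)$, so that $B(0,L)\setminus\mathcal G\subset\mathcal B$. Put $\sigma'_0:=0$. Let $\sigma_i$ be the first time from $\sigma_{i-1}'$ on at which $X\in\mathcal G$. Choose one of these good sites $z_i$ with $X_{\sigma_i}\in B(z_i,1)$, and let $\sigma_i'$ be the next hitting time of $\partial B(z_i,2)$.

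Before time $\sigma$, the path moves by at most $3\sqrt L$ between $\sigma_{i-1}'$ and $\sigma_i$, because we are on $\Omega_{\eps,L}$. It moves by at most $3$ between $\sigma_i$ and $\sigma_i'$. It must cover the distance $L/2$ to reach $\partial B(0,L)$. Therefore $\sigma<\infty$ implies $\sigma_k'<\infty$, where $k:=\lfloor\sqrt L/13\rfloor$.

By Lemma \ref{lem.hold}, on $\{\sigma_i<\infty\}$ the event $\{\sigma_i'-\sigma_i\ge\tau_1\}$ has conditional probability at least $p$. Hence
$$E_{\sigma_i}\big[e^{-(\sigma_i'-\sigma_i)/\tau_1}\big]\le1-p+p/e\le1-p/2 .$$
On $\{\sigma_k'<\infty\}$, the first $k$ of these durations add up to at most $T$. It follows that
$$P(\sigma<\infty)\le e^{T/\tau_1}(1-p/2)^k .$$
Insert this bound in \eqref{rep} and let $t_0\downarrow0$.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{th.main}]
{\bf Step 1: periodic approximations.} Let $j$ be large, $L=2^j$ and $\ell=16L$. Compose $u_0$, in each coordinate, with the $\ell$-periodic triangle wave that equals the identity on $[-4L,4L]$. This gives a periodic function $u_0^j$ that equals $u_0$ on $B(0,4L)$ and satisfies Assumption \ref{ass.u0} with the same $K$. Let $u_\eps^j$ be the solution on $\T_\ell$ started from $u_0^j$.

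Apply Lemma \ref{lem.apriori} to this periodic problem, with barriers built from the periodic noise, and let $R\to\infty$. We find that $|u^j_\eps-u_0^j|$ is bounded by $C_1$ times the maximum of $\ell^d$ random variables, each distributed as $N_0$. Hence
\begin{equation}\label{e1}
\P\Big(\sup_{[0,T]\times\R^d}|u_\eps^j-u_0^j|>\tfrac12\sqrt L\Big)\le CL^{-2}.
\end{equation}
On $B(0,4L)$, both $u_\eps^j$ and $u_\eps^{j+1}$ solve \eqref{eq} with the noise $\xi_\eps$. By \eqref{e1}, both are $L$-admissible outside an event of probability $CL^{-2}$. Apply Proposition \ref{prop.local} and sum over $j$. The sequence $u_\eps^j$ converges locally uniformly, almost surely, to a solution $u_\eps$. Moreover, for large $j$ and uniformly in $\eps$,
\begin{align}
\P\Big(\sup_{[0,T]\times B(0,L/2)}|u_\eps-u_\eps^j|>Ce^{-c\sqrt L}\Big)&\le CL^{-2},\label{e2}\\
\P\Big(\sup_{[0,T]\times B(0,L/2)}|u_\eps-u_0|>\sqrt L\Big)&\le CL^{-2}.\label{e3}
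\end{align}

\vspace{0.3em}
{\bf Step 2: proof of (i).} By \eqref{e3} and the Borel--Cantelli lemma, $u_\eps$ has the required growth. Almost surely, $\Omega_{\eps,2^j}$ holds for all large $j$. Any two solutions with the stated growth are $2^j$-admissible for all large $j$, so they coincide by Proposition \ref{prop.local}.

\vspace{0.3em}
{\bf Step 3: proof of (ii).} For each $j$, Theorem \ref{th.torus} shows that $u_\eps^j$ converges uniformly, in probability, as $\eps\to0$. Since \eqref{e2} is uniform in $\eps$, the family $u_\eps$ is Cauchy in probability for locally uniform convergence. The estimate \eqref{e3} passes to the limit, and the Borel--Cantelli lemma gives the growth of $u$.

\vspace{0.3em}
{\bf Step 4: proof of (iii).} Use \eqref{e3} with a power of two $L\in[8L_\eps,16L_\eps)$. It shows that $u_\eps$ is $L_\eps$-admissible with probability tending to $1$. By Lemma \ref{lem.perc} and Proposition \ref{prop.local}, $\widetilde u_\eps-u_\eps$ tends to $0$ locally uniformly, in probability.
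\end{proof}

\begin{Remark}\rm
The estimate \eqref{e2} also passes to the limit. So $u$ is the almost sure limit, as $j\to\infty$, of the periodic solutions of Theorem \ref{th.torus}. In the cases of Remark \ref{rem.ex}, it is therefore independent of the mollifier. It also inherits the comparison principle and the contraction property \eqref{contr}.
\end{Remark}

\end{document}
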